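\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\title{Universal hole filling for the fractional porous medium flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\vu}{\mathbf u}
\newcommand{\vx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We study how a vacuum ball closes under the porous medium flow with fractional pressure, in every dimension and for every fractional order. For bounded, radially nondecreasing data with a jump at the edge of the hole, we prove that the solution converges at the closing time to one universal self-similar solution. Its exponent determines the closing rate and the cusp that is left behind. The same exponent gives the optimal bound on the density for all bounded radial solutions with a hole. These are nonlocal versions of the focusing theorem of Angenent and Aronson.
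\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
This paper concerns the continuity equation
\begin{equation}\label{eq:main}
\pa_t\rho+\nabla\cdot(\rho\vu)=0,\qquad \vx\in\R^n,\quad n\geq1,
\end{equation}
whose velocity comes from a fractional pressure,
\begin{equation}\label{eq:velo}
\vu=-\nabla\Lambda^{\alpha-2}\rho,\qquad \Lambda=(-\Delta)^{1/2},\quad 0<\alpha<2.
\end{equation}
We write $r=|\vx|$ and take an initial density with a hole:
\begin{equation}\label{eq:h1}\tag{H1}
\rho_0=\rho_0(r)\geq0\ \text{ is bounded, and vanishes for } r<R_0,\text{ where }R_0>0.
\end{equation}
The surrounding fluid may fill the hole at a finite time $T$, called the focusing time. The \emph{focusing problem} asks how fast the hole closes, what singularity appears at time $T$, and whether the answers depend on $\rho_0$.

\subsection*{Regularity of the flow}
Caffarelli and V\'azquez \cite{CV} constructed weak solutions of \eqref{eq:main}-\eqref{eq:velo}. For $n=1$, Biler, Karch and Monneau \cite{BKM} treated the equation as a dislocation model, using viscosity solutions for the primitive of $\rho$. Weak solutions are H\"older continuous \cite{CSV,CV2}, but the proofs do not identify the best exponent; see also the survey \cite{V}. The Barenblatt solutions of \cite{BIK} are $C^{\alpha/2}$ at their free boundary.

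Vacuum is known to destroy smoothness. On the circle, Tan \cite{Tan} showed that even data which increase away from a vacuum point keep this monotonicity, generate an inward velocity, and cannot stay bounded in $C^1$. Arnaiz and Castro \cite{AC} obtained singularities in finite time. These results do not give the shape of the singularity.

\subsection*{The local equation}
The endpoint $\alpha=2$ is a classical porous medium equation. Aronson and Graveleau \cite{AG} found a self-similar focusing solution, whose exponent is not determined by scaling. Angenent and Aronson \cite{AA} proved that it describes the filling of radial holes in general. The first result rests on a phase plane analysis. The second uses the fact that the number of intersections of two solutions cannot increase. Neither tool is available for $\alpha<2$.

\subsection*{The explicit case}
For $n=\alpha=1$, the system reduces to the complex Burgers equation and can be solved along characteristics \cite{CC}. Holes then close with a cube root cusp, as in Biane's study of free convolution \cite{Biane}. For other values of $(n,\alpha)$, we know of no published result on the rate at which a general solution focuses.

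\subsection*{The main results}
We solve the radial focusing problem for all $n$ and $\alpha$ in the following class of data:
\begin{equation}\label{eq:h2}\tag{H2}
\rho_0\ \text{ is nondecreasing in $r$, and }\ \inf_{r>R_0}\rho_0>0.
\end{equation}
As in \cite{BKM}, a solution is a density whose mass function is a viscosity solution of the integrated equation. The definition is given in section \ref{sec:est}. There we also prove existence and uniqueness up to the time $T\in(0,\infty]$ at which the hole disappears.

\begin{theorem}\label{thm:main}
Let $n\geq1$ and $0<\alpha<2$. There exist $\gamma=\gamma(n,\alpha)\in(0,\alpha)$ and a self-similar solution
\[
\varrho(r,t)=|t|^{\frac{\gamma}{\alpha-\gamma}}\,\Psi\big(r|t|^{-\frac1{\alpha-\gamma}}\big)\quad(t<0),\qquad \varrho(r,0)=r^\gamma,
\]
where $\Psi$ is nondecreasing with support $[R_*,\infty)$, $R_*>0$, such that the following holds. If $\rho_0$ satisfies \eqref{eq:h1}-\eqref{eq:h2}, then $T<\infty$, and there is $K>0$ such that
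\begin{equation}\label{eq:conv}
\lambda^{-\gamma}\rho(\lambda r,T+\lambda^{\alpha-\gamma}t)\to K\varrho(r,Kt)\qquad\text{as }\lambda\to0,
\end{equation}
in $L^1_{loc}(\R^n)$, locally uniformly in $t\leq0$. The radius $R(t)$ of the hole and the final density satisfy
\[
\lim_{t\uparrow T}\frac{R(t)}{\big(K(T-t)\big)^{1/(\alpha-\gamma)}}=R_*,\qquad
\lim_{r\to0}\frac{\rho(r,T)}{r^\gamma}=K.
\]
\end{theorem}

Our second result needs no monotonicity and no lower bound, so it includes compactly supported data. Let $\bar\rho$ be the solution with initial density $\one_{\{r>1\}}$, and let $\bar T$ be its focusing time.

\begin{theorem}\label{thm:sharp}
Let $\rho_0$ satisfy \eqref{eq:h1}, with $\mu=\|\rho_0\|_\infty>0$. For every finite $t\in(0,T]$ and a.e.\ $r>0$,
\begin{equation}\label{eq:sharp}
\rho(r,t)\leq\mu\,\bar\rho\Big(\big(\tfrac{\bar T}{\mu t}\big)^{1/\alpha}r,\ \bar T\Big)\leq C(n,\alpha)\,\mu\,(\mu t)^{-\gamma/\alpha}\,r^\gamma .
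\end{equation}
The first inequality is an equality when $\rho_0=\mu\one_{\{r>R_0\}}$ and $t=T$.
\end{theorem}

Together, the theorems show that $\gamma$ is the optimal H\"older exponent of radial solutions at a focusing point.

In place of counting intersections, we compare $\rho$ with a whole family of rescalings of $\bar\rho$. If the mass function of $\rho$ crosses each member of the family at most once, in a fixed direction, then it keeps doing so. This resembles the steepness comparison of \cite{KPP}, and the condition on the kernel behind it is stochastic monotonicity of a jump process, cf.\ \cite{Daley}. Long range interactions make the comparison improve from scale to scale.

Section \ref{sec:est} introduces the mass function, a regularized equation and the basic estimates. In section \ref{sec:ref} we study $\bar\rho$, and in section \ref{sec:strict} we strengthen one of its monotonicity properties. The single crossing principle is proved in section \ref{sec:cross} and improved in section \ref{sec:contr}. Section \ref{sec:proof} contains the proofs of the theorems, and section \ref{sec:discuss} lists what remains open.

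\section{The mass function and a priori estimates}\label{sec:est}

\subsection{The integrated equation}
We set
\[
\beta=n+\alpha,\qquad x=\log r,\qquad M(x,t)=\int_0^{r}\rho(s,t)s^{n-1}ds,
\]
and regard $\rho=e^{-nx}M_x$ as a function of $x$. With $v=M/r^n$, we have $\rho=\nabla\cdot(\vx v)$, and so $\vu=\Lambda^\alpha(\vx v)$. By Bochner's relation (see \cite{DKK}), $\vu$ equals $\vx$ times the fractional Laplacian of the radial function $v$ in $\R^{n+2}$. This defines $\vu$ for bounded densities as well. Integrating over spheres in $\R^{n+2}$, we get $\vu=-h[M]\vx$ and
\begin{equation}\label{eq:M}
M_t=h[M]M_x,\qquad h[M](x)=e^{-\beta x}\,\text{p.v.}\!\int_\R J(z)\big(M(x+z)-e^{nz}M(x)\big)dz.
\end{equation}
Here $J(z)=e^{2z-(\beta+2)z_+}F(e^{-2|z|})$, and
\begin{equation}\label{eq:F}
F(\zeta)=c_{n,\alpha}\,{}_2F_1\Big(\tfrac\beta2+1,\tfrac\alpha2+1;\tfrac n2+1;(1-\eps)\zeta\Big)=\sum_{j\geq0}f_j\zeta^j,
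\end{equation}
with $c_{n,\alpha}>0$ and $\eps=0$. We regularize the equation by taking $\eps\in(0,\frac12]$ in \eqref{eq:F}. The positive constants $c,C$, and those hidden in $\asymp$, never depend on $\eps$.

All $f_j$ are positive, $F'\geq cF$, and
\begin{equation}\label{eq:J}
J(z)\asymp(|z|+\eps)^{-1-\alpha},\qquad|J(z)-J(-z)|\leq C|z|J(z),\qquad|z|\leq1.
\end{equation}
Moreover, $h[e^{nx}]=0$ and $h[1]=-c_*e^{-\beta x}$, where
\[
c_*=\int_0^\infty F(e^{-2z})(e^{-\alpha z}-e^{-2z})(1-e^{-nz})dz\asymp1.
\]
For every $\eps$, equation \eqref{eq:M} is invariant under the two scalings
\begin{equation}\label{eq:scale}
M\mapsto \mu M(x,\mu t),\qquad M\mapsto M^\ell(x,t)=e^{n\ell}M(x-\ell,e^{-\alpha\ell}t).
\end{equation}

The kernel of $h$ is $k(x,y)=e^{-\beta x}J(y-x)$. It equals $e^{-\beta y}F(e^{2(x-y)})$ for $y>x$, and $e^{2y-(\beta+2)x}F(e^{2(y-x)})$ for $y<x$. Hence, for every $p\in[0,\beta]$,
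\begin{equation}\label{eq:sign}
k_x+pk\geq ce^{2(x-y)}k\quad(y>x),\qquad k_x+pk\leq-2k\quad(y<x).
\end{equation}

A \emph{solution} is a continuous function $M$, with $M(-\infty,t)=0$ and bounded density $\rho\geq0$, which solves \eqref{eq:M} in the viscosity sense \cite{BI}. That is, if a $C^2$ function $\varphi$ touches $M$ from above (below) near a point, then $\varphi_t\leq h[M_\varphi]\varphi_x$ (respectively $\geq$) at that point. Here $M_\varphi$ equals $\varphi$ in the neighborhood and $M$ elsewhere. The definition also makes sense for $\varrho$, as $\gamma<\alpha$. A solution \emph{has a hole} on $[0,t_1]$ if it vanishes on $(-\infty,x_0]\times[0,t_1]$ for some $x_0$.

\subsection{Regularized solutions}
Let $\eps>0$. The kernel is now bounded, and $h[f](x)=\int G(x,y)df(y)$, where $G(\cdot,y)=h[\one_{(y,\infty)}]$ is given by
\begin{equation}\label{eq:G}
G(x,y)=\begin{cases}\sum_j\frac{f_j}{\beta+2j}e^{-\beta y+2j(x-y)},&x<y,\\[3pt]
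-e^{-\beta x}\big(c_*+\sum_j\frac{f_j}{2j+2}e^{-(2j+2)(x-y)}\big),&x>y.\end{cases}
\end{equation}
Differentiating term by term, we find
\begin{equation}\label{eq:Gsign}
G_x+pG\geq0\qquad\text{for }x\neq y,\quad p\in[0,\beta].
\end{equation}

For $\eps>0$, we always take $\rho_0$ to vanish for $x<a_0$, and to be smooth on $[a_0,\infty)$ with bounded derivatives. The characteristics solve
\[
\dot X(\xi)=-\int G\big(X(\xi),X(\xi')\big)dM_0(\xi').
\]
Since $G$ is smooth on each side of the diagonal, this is an ODE with a smooth vector field on $\{X-\mathrm{id}\in C_b^j,\ \inf X_\xi>0\}$, for every $j\geq1$. We obtain a solution which is smooth for $x\geq a(t):=X(a_0,t)$ and zero for $x\leq a(t)$. We call $a(t)$ the \emph{front}; derivatives there are taken from the right. It satisfies
\begin{equation}\label{eq:front}
-\dot a=h[M](a)=\int_a^\infty k(a,y)M(y)dy.
\end{equation}
We write $h=h[M]$ and $D_t=\pa_t-h\pa_x$. As $M$ is constant along characteristics, it is a viscosity solution.

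The next proposition is a radial analogue of the monotonicity and velocity estimates in \cite{Tan}.

\begin{proposition}[Maximum principle and monotonicity]\label{prop:mono}
Let $\eps>0$. Then $\rho\leq\sup\rho_0$. If $\rho_0$ is nondecreasing, so is $\rho(\cdot,t)$, and
\begin{equation}\label{eq:inward}
h(x,t)\geq ce^{-n(x-a)}e^{-\beta x}M(x,t),\qquad x\geq a(t).
\end{equation}
\end{proposition}
\begin{proof}
Put $w=(G_x+nG)e^{ny}\geq0$. Since constant densities give $h=0$,
\[
D_t\rho=\rho\,(h_x+nh)=\rho\int w(x,y)\big(\rho(y)-\rho(x)\big)dy.
\]
This gives the upper bound. Next, $D_t\rho_x$ is a bounded multiple of $\rho_x$, plus $\rho\int w_x(\rho(y)-\rho(x))dy$. By \eqref{eq:G}, $w_x$ has the sign of $y-x$. So Gronwall's inequality for $\sup(\rho_x)_-$ gives $\rho_x\geq0$.

A nondecreasing density is a superposition of the densities $\one_{(y,\infty)}$, $y\geq a$. For each of them, $h>0$ when $x<y$, and
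\begin{equation}\label{eq:ball}
h(x)=e^{ny-\beta x}\Big(\frac{c_*}n+\sum_j\frac{f_j\,e^{-(2j+2)(x-y)}}{(2j+2)(n+2j+2)}\Big),\qquad x\geq y.
\end{equation}
Hence $h\geq ce^{na-\beta x}\rho$, and $\rho\geq ne^{-nx}M$ yields \eqref{eq:inward}.
\end{proof}

The derivative $\pa_x^{j+1}h(x)$ is linear in $\rho(x),\dots,\pa_x^j\rho(x)$ and in an integral of $\rho$, with coefficients $O_\eps(e^{-\alpha x})$. So all derivatives of $\rho$ stay bounded along a characteristic as long as it is bounded below. The solution therefore exists until a time $T_\eps\leq\infty$, and $a\to-\infty$ at that time if it is finite. It is smooth up to time $T_\eps$ on bounded sets of $x$.

\subsection{Uniqueness and convergence}
\begin{lemma}\label{lem:comp}
Let $\eps\in[0,\frac12]$, and consider solutions with $\rho\leq1$.
\begin{enumerate}
\item For $\eta\in(0,1)$ there is $c_\eta>0$ such that
\[M(x-\eta,t_1)\leq M(x,t)\leq M(x+\eta,t_1)\quad\text{if }\ 0\leq t-t_1\leq c_\eta e^{\alpha x}.\]
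\item Initially ordered solutions remain ordered while both have holes.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix $x_0$ and put $s=C_\eta e^{-\alpha x_0}(t-t_1)$. Take smooth nondecreasing functions $g_1,g_2$ such that $g_1=0$ on $(-\infty,\frac\eta2]$ and $g_1(z)=2e^{nz}$ on $[\eta,\infty)$, while $g_2=0$ on $(-\infty,-\eta]$ and $g_2=1$ on $[-\frac\eta2,\infty)$. Consider
\[
M(x_0+\eta,t_1)+e^{nx_0}g_1(x-x_0+s),\qquad M(x_0-\eta,t_1)\,g_2(x-x_0-s).
\]
By \eqref{eq:J}, for large $C_\eta$ these are a smooth supersolution and subsolution while $s\leq\eta/2$. They enclose $M$ at time $t_1$, and hence afterwards. Evaluate at $x_0$.

(2) Let $M^1_0\leq M^2_0$. It is enough to show $M^1\leq\tilde M$, where $\tilde M(x,t)=M^2(x+\eta,e^{\beta\eta}t)$ is again a solution. If this fails before some time $t_2$, then for small $\lambda>0$ the function
\[
M^1(x,t)-\tilde M(y,s)-\frac{(x-y)^2}{2\delta_1}-\frac{(t-s)^2}{2\delta_2}-\frac\lambda{t_2-t},\qquad|x-y|\leq\frac\eta3,
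\]
has a positive supremum. It is attained: for large $x$ we have $M^1(x,t)\leq\tilde M(y,s)$ by (1), and $M^1$ vanishes near $-\infty$. For small $\delta_1,\delta_2$, the maximum point is interior. There $M^1(x)>\tilde M(y)$, and
\[
M^1(x+z)-M^1(x)\leq\tilde M(y+z)-\tilde M(y)\qquad\text{for all }z.
\]
Since $c_*>0$, we get $e^{\beta x}h[M^1_\varphi]\leq e^{\beta y}h[\tilde M_\varphi]+o(1)$ as the test neighborhoods shrink. Both test functions have the same slope, which is nonnegative. So, with $\tau=(t-s)/\delta_2$,
\[
e^{\beta x}(\tau+\lambda t_2^{-2})\leq e^{\beta y}\tau.
\]
Letting $\delta_1\to0$ with $\delta_2$ fixed gives a contradiction.
\end{proof}

\begin{proposition}\label{prop:exist}
Let $\eps=0$ and assume \eqref{eq:h1}. There is a maximal $T>0$ for which a solution exists with a hole on each $[0,t_1]$, $t_1<T$. It is unique, and extends continuously to $t=T$ if $T<\infty$.

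Let regularized data $\rho_0^\eps$ be uniformly bounded, have the same front, and converge to $\rho_0$ in $L^1_{loc}$. Then $\liminf T_\eps\geq T$, and $M^\eps\to M$ locally uniformly for $t<T$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:comp}(1), the $M^\eps$ are equicontinuous and have a common hole for a short time. Their limits are solutions by the stability of viscosity solutions, and Lemma \ref{lem:comp}(2) gives uniqueness. The extension to $T$ follows from Lemma \ref{lem:comp}(1).

Suppose now that $M=0$ for $x\leq x_0+1$ and $t\leq t_1$, where $x_0\leq a_0$. We must show that the $M^\eps$ have a common hole on $[0,t_1]$. Choose $C_0$ with $\int_{x_0+1}^\infty kM^\eps dy\leq C_0-1$ for $x\leq x_0$, and set $x_-=x_0-1-C_0t_1$. Let $t_\eps\leq t_1$ be the last time up to which $M^\eps(x_--1,t)=0$. By compactness and uniqueness,
\[
\delta:=\sup_{t\leq t_\eps}M^\eps(x_0+1,t)\to0.
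\]
On $x\leq x_0+1$, compare $M^\eps$ with $\delta g_2(x-x_0+C_0t)$. This barrier is nonconstant only in $[x_-,x_0]$. At a contact point there, $h[M^\eps]\leq C\delta+C_0-1\leq C_0$ for small $\eps$. So $M^\eps$ stays below the barrier, and $M^\eps(x_-,t)=0$ for $t\leq t_\eps$. By \eqref{eq:front}, $a(t)$ also stays bounded below. Hence $t_\eps=t_1$.
\end{proof}

In sections \ref{sec:ref}-\ref{sec:contr} we fix $\eps>0$, and write $T$ for $T_\eps$.

\section{The reference solution}\label{sec:ref}
Let $\bar M$ be the solution with initial density $\one_{\{x>0\}}$, and $\bar T$ its focusing time. In this section and the next, we write $M$ for $\bar M$.

\subsection{Three monotone quantities}
Time translation and the scalings \eqref{eq:scale} give three solutions of the linearized equation $D_tf=M_xh[f]$, namely
\[
M_t,\qquad M+tM_t,\qquad W=M_x-nM+\alpha tM_t.
\]
They are extended by zero for $x<a$. On $x\geq a$, define
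\begin{gather*}
P=\frac{M+tM_t}W,\qquad Q=-\frac{M_t}W,\qquad A=\frac{M_x}W,\qquad B=\frac MW,\\
p=\frac{A_x}A,\qquad b=\frac{B_x}A,\qquad\theta=\frac BA=\frac M{M_x}\leq\frac1n .
\end{gather*}
These quantities satisfy
\begin{equation}\label{eq:alg}
B=P+tQ,\quad A=1+nB+\alpha tQ,\quad Ah=-Q,\quad B_x=A-\frac{BW_x}W.
\end{equation}

\begin{proposition}\label{prop:cone}
For $0<t<\bar T$, we have $W>0$, $W_x\geq0$, $P_x>0$ and $Q_x\geq0$. Consequently,
\begin{equation}\label{eq:cone}
0\leq p\leq\beta,\qquad0\leq b\leq1,\qquad-\frac bt\leq h_x+ph\leq0,
\end{equation}
$h$ is nonincreasing on $[a,\infty)$, and
\begin{equation}\label{eq:drop}
h(x)\leq\big(1-n\theta(x)\big)h(a).
\end{equation}
\end{proposition}
\begin{proof}
Fix $t_1<\bar T$. In this proof only, constants may depend on $\eps$ and $t_1$. At $t=0$ we have $W=1$ and $P=M$, and $Q=-e^{nx}h$ is increasing by \eqref{eq:ball}.

The operator $f\mapsto M_xh[f]$ is bounded on $L^\infty$ and on $e^{nx}L^\infty$. It is a positive operator plus a bounded multiplier. Hence $W$ is bounded above and below by positive constants, and $M_t$ is bounded. Differentiating the equation, we see that $W_x$, $Q_x$ and $e^{-nx}P_x$ are bounded. Let $\delta(t)$ be the supremum of their negative parts. By \eqref{eq:alg},
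\begin{equation}\label{eq:Ax}
A_x=nP_x+\beta tQ_x=\beta B_x-\alpha P_x,
\end{equation}
and so $-C\delta\leq p\leq\beta+C\delta$.

If $f$ solves the linearized equation, then $\tau=f/W$ satisfies
\begin{equation}\label{eq:markov}
D_t\tau=A\int k(x,y)W(y)\big(\tau(y)-\tau(x)\big)dy.
\end{equation}
Therefore, for $\tau=P$ or $Q$, and with bounded coefficients $m_1,m_2$,
\begin{align*}
D_t\tau_x&=m_1\tau_x+A\int\big(k_x+p(x)k\big)W(y)\big(\tau(y)-\tau(x)\big)dy,\\
D_tW_x&=m_2W_x+AW\int\big(G_x+p(x)G\big)dW(y).
\end{align*}
The measure $dW$ includes a positive atom at the front. By \eqref{eq:sign} and \eqref{eq:Gsign}, the integral terms are at least $-C\delta$ for $Q$ and $W$, and at least $-C\delta e^{nx}$ for $P$. Gronwall's inequality gives $\delta=0$. Then $D_tP_x\geq m_1P_x$, so $P_x>0$.

Now \eqref{eq:cone} follows from \eqref{eq:alg} and \eqref{eq:Ax}, since $h_x+ph=-Q_x/A$ and $tQ_x\leq B_x$. Finally, $Ah$ is nonincreasing and $A(1-n\theta)=1+\alpha tQ$ is nondecreasing. As $\theta(a)=0$, this gives \eqref{eq:drop}.
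\end{proof}

\subsection{Estimates at all scales}
We denote
\[
H=e^{-\beta x}M,\qquad M_*=M(\cdot,\bar T),\qquad H_*=e^{-\beta x}M_*.
\]
The next proposition shows that $1/H_*(x)$ is the time scale at position $x$.

\begin{proposition}\label{prop:unif}
There are constants $t_0,\nu_0>0$ and $x_1\leq-1$ such that $a\geq-\frac12$ on $[0,2t_0]$, $\bar T\leq C$, $H_*(0)\asymp1$, and
\begin{equation}\label{eq:E1}
e^{-\beta z}H_*(x)\leq H_*(x+z)\leq Ce^{-\nu_0z}H_*(x),\qquad x\in\R,\ z\geq0.
\end{equation}
Moreover, for $t\in[t_0,\bar T]$ and $d>0$,
\begin{alignat}{2}
&M(x,t)\geq c_dM_*(x)&\qquad&\text{if }x\geq a+d,\label{eq:E2}\\
&h\asymp1/A\asymp H_*(x)&&\text{if }a\leq x\leq x_1.\label{eq:E3}
\end{alignat}
\end{proposition}
\begin{proof}
The time $t_0$ comes from Lemma \ref{lem:comp}(1). We will use averages of $h$. If $\chi\in C_c^\infty((x,x+d))$ with $d\leq2$, then $\int\chi h[f]=\int\Theta f$. Here $\Theta(y)=\int\chi(x')k(x',y)dx'$ for $y\notin(x,x+d)$, and by \eqref{eq:J},
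\begin{equation}\label{eq:Theta}
|\Theta(y)|\leq C\|\chi\|_{C^2}\,e^{-\beta x}\min\{e^{2(y-x)},e^{-\beta(y-x)}\}.
\end{equation}
Note also that $M$ is convex in $x$, so $M_x(x)\leq M(x+1)$.

\emph{Step 1: the speed of the front.}
Let $0\leq\chi\in C_c^\infty((a,a+d))$, and apply \eqref{eq:Theta} to $-\chi'$. With \eqref{eq:sign}, we get
\begin{equation}\label{eq:tidal}
0\geq\int\chi h_x\geq c\|\chi\|_{L^1}\int_{a+d}^\infty e^{2(a-y)}H\,dy-C\|\chi\|_{C^3}H(a+d).
\end{equation}
It follows that
\begin{equation}\label{eq:double}
M(a+2)\leq C_dM(a+d).
\end{equation}
In particular $\theta(a+1)\geq c$, and \eqref{eq:drop} gives
\begin{equation}\label{eq:gap}
h(a+1)\leq(1-c)h(a).
\end{equation}
Next, use \eqref{eq:tidal} on $(a,a+2)$, with $\chi=1$ on $[a+d,a+1]$. This gives $h(a+d)-h(a+1)\leq C_dH(a+1)$. Also,
\begin{equation}\label{eq:U}
1/A=1-n\theta+\alpha th,
\end{equation}
so $p\leq\beta$ implies $1+\alpha th(a)\leq e^{\beta d}(1+\alpha th(a+d))$. Combining these with \eqref{eq:gap},
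\[
c\,h(a)\leq Cd\big(h(a)+1/t\big)+C_dH(a+1).
\]
By \eqref{eq:front} and $M\geq M_0$, we have $h(a)\geq c\int_a^\infty H\geq c$. Taking $d$ small, we conclude that
\begin{equation}\label{eq:speed}
c\int_a^\infty H\,dy\leq h(a)\leq CH(a+1),\qquad t\geq t_0.
\end{equation}

\emph{Step 2: decay of $H$.}
We claim that $\int_x^\infty H\leq CH(x)$ for all $x\geq a+1$ and all $t$. At $x=a+1$ this is \eqref{eq:speed} if $t\geq t_0$. If $x=a+1$ and $t\leq t_0$, or if $t=0$, it follows from $M_0\leq M\leq e^{nx}/n$. In general,
\[
\frac\beta{H(x)}\int_x^\infty H\,dy=1+\frac1{M(x)}\int_x^\infty e^{-\beta(y-x)}dM(y).
\]
Since $h$ is nonincreasing, characteristics move apart. As they carry the mass, the right side is nonincreasing along them. This proves the claim.

Because $H(x)\leq\beta\int_x^\infty H$, the claim implies
\begin{equation}\label{eq:decay}
H(x+z)\leq Ce^{-\nu_0z}H(x),\qquad x\geq a+1,\ z\geq0.
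\end{equation}
Thus $h(a)\geq ce^{-\nu_0a}$, and $\bar T\leq C$. Letting $t\to\bar T$ gives \eqref{eq:E1}, and $H_*(0)\asymp H_*(1)\asymp1$.

\emph{Step 3: comparison with $M_*$.}
Let $t\geq t_0$ and $x\geq a+1$. Averaging the nonincreasing function $h$ over $(x-1,x)$, we get
\[
h(x)\leq CH(x)\leq Ce^{-\nu_0(x-a)}h(a).
\]
By \eqref{eq:gap}, along the characteristic through $x$ the distance to the front grows at least linearly in $|a|$. So this characteristic moves by at most $C$ before time $\bar T$. Therefore $M(x,t)\geq M_*(x-C)\geq cM_*(x)$. With \eqref{eq:double}, this proves \eqref{eq:E2}. We have also obtained
\begin{equation}\label{eq:time}
h\leq CH_*\ \text{ on }[a,\infty),\qquad h(a)\asymp H_*(a),\qquad\bar T-t\leq C/H_*(a).
\end{equation}

\emph{Step 4: the lower bound on $h$.}
By \eqref{eq:U} and $p\leq\beta$, the function $1+h$ changes by a bounded factor over unit intervals of $[a,\infty)$. So $1+h(x)\geq cH_*(x)$ when $x\leq a+3$.

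If $a+3<x\leq-1$, take a bump $\chi\geq0$ of unit mass in $(x,x+1)$, and put $Y=1+\int\chi h$. Since $\Theta\geq0$ outside $(x,x+1)$,
\[
\dot Y=\int\Theta\,hM_x\geq-CH_*(x)Y
\]
from the time when $a=x-2$. At that time $Y\geq cH_*(x)$, and the remaining time is at most $C/H_*(x)$. Hence again $1+h(x)\geq Y\geq cH_*(x)$. Choosing $x_1$ sufficiently negative gives \eqref{eq:E3}.
\end{proof}

\section{A strict monotonicity estimate}\label{sec:strict}
We need a quantitative version of $B_x\geq0$. Its proof uses a commutator bound, in which the monotonicity of $\rho$ replaces any smoothness of the solution.

\begin{lemma}\label{lem:comm}
Let $t\geq t_0$, $a\leq x\leq x_1$ and $0<\nu\leq\nu_0/2$. Suppose $|g'|+|g''|+|g'''|\leq\delta$ on $[x-1,x+1]$, and
\[
|g(y)-g(x)|+|g'(y)|\leq\delta e^{\nu(y-x)_+}\qquad\text{for all }y.
\]
Then $\cC=h[gM]-g\,h[M]$ satisfies $|\cC(x)|+|\cC_x(x)|\leq C\delta H_*(x)$.
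\end{lemma}
\begin{proof}
We have $\cC=e^{-\beta x}\int J(z)(g(x+z)-g(x))M(x+z)dz$. Differentiate under the integral, and recall that $M,M_x\leq CM_*$. The region $|z|>1$ is controlled by \eqref{eq:E1}. For $|z|\leq1$, expand $g$ and $g'$ to first order and use \eqref{eq:J}. The only term which is not immediately bounded is $g'(x)e^{-\beta x}$ times
\[
I=\int_0^1zJ(z)\big(M_x(x+z)-M_x(x-z)\big)dz.
\]
The integrand is nonnegative, and $zJ(z)\leq C(1+\int_z^1J)$. Therefore
\[
I\leq CM_*(x)+C\int_0^1J(z)\big(M(x+z)+M(x-z)-2M(x)\big)dz.
\]
The last integral equals $e^{\beta x}h(x)+O(M_*(x))$, which is $O(M_*(x))$ by \eqref{eq:time}.
\end{proof}

\begin{proposition}\label{prop:strict}
There is a constant $x_2\leq x_1$ such that
\begin{equation}\label{eq:strict}
B_x\geq cB,\quad\text{that is,}\quad b\geq c\,\theta,\qquad\text{for }a\leq x\leq x_2.
\end{equation}
\end{proposition}
\begin{proof}
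We first show that $P$ increases by a definite amount over bounded distances. By \eqref{eq:alg}, $\alpha P=1+A(\beta\theta-1)$. Also, $(\log H)_x=1/\theta-\beta$. So by \eqref{eq:decay}, for large $L$ there is a point of $[x+L/2,x+L]$ where $\beta\theta-1\geq c$. At that point $A\geq ce^{\nu_0L/2}/H_*(x)$, whereas $A(x)\leq C/H_*(x)$. Fixing $L$ large, we get
\begin{equation}\label{eq:Pgap}
P(x+L)-P(x)\geq1/H_*(x),\qquad a\leq x\leq x_1-L.
\end{equation}

Now fix $t_1<\bar T$ and $x_0\in[a(t_1),x_2]$. If $x_2$ is sufficiently negative, then $t_2=t_1-1/H_*(x_0)\geq t_0$. Take $\chi\in C_c^\infty((-1,1))$ with $\chi(0)=0$ and $\chi'(0)=1$. For a small $\eta>0$, set
\[
g(x,t)=\eta\,H_*(x_0)(t-t_2)\chi(x-x_0),\qquad\tau=P-gB,\qquad t_2\leq t\leq t_1.
\]
Then $\tau$ satisfies \eqref{eq:markov} with the additional term
\[
E=A(gh+\cC)-(g_t-hg_x)B.
\]
By \eqref{eq:cone}, \eqref{eq:E3} and Lemma \ref{lem:comm}, $|E_x|\leq C\eta AH_*(x_0)$ for $|x-x_0|\leq1$.

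We have $\tau_x>0$ at time $t_2$, and also outside the support of $g$. Suppose $\tau_x$ vanishes for the first time at $(x,t)$. Then $\tau(\cdot,t)$ is nondecreasing, and
\[
0\geq\frac{D_t\tau_x}A\geq\int(k_x+pk)W(y)\big(\tau(y)-\tau(x)\big)dy-C\eta H_*(x_0).
\]
The integrand is nonnegative. For $y\in[x+L,x+L+1]$, we have $W=M_x/A\geq cM_*H_*$, and $\tau(y)-\tau(x)\geq c/H_*(x_0)$ by \eqref{eq:Pgap}. So the integral is at least $cH_*(x_0)$. This is a contradiction for small $\eta$.

At $(x_0,t_1)$, the inequality $\tau_x>0$ reads $P_x>\eta B$. Since $B_x\geq P_x$, we are done.
\end{proof}

\section{The single crossing principle}\label{sec:cross}
From now on, $M$ is a general regularized solution, with front $a$ and focusing time $T$.

\subsection{The extremal property}
\begin{proposition}\label{prop:extremal}
Suppose $\sup\rho_0<1$, and let $0<t<T$. For each $x\geq a(t)$, there is a unique $\ell>\ell_*(t):=\frac1\alpha\log(t/\bar T)$ such that $x$ lies in the support of $\bar M^\ell(\cdot,t)$ and $M(x,t)=\bar M^\ell(x,t)$. At this point,
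\begin{equation}\label{eq:extremal}
M_x<\pa_x\bar M^\ell\leq\pa_x\bar M^{\ell_*(t)}.
\end{equation}
\end{proposition}
\begin{proof}
The derivative $-\pa_\ell\bar M^\ell$ is a rescaling of $W$, and we keep the notation $W,A,p$ for the rescaled functions. Since $W>0$, the graphs of the $\bar M^\ell(\cdot,t)$ over their supports foliate the region under $\bar M^{\ell_*(t)}$. Since $W_x\geq0$, the second inequality in \eqref{eq:extremal} holds.

Put $\sigma(x,t)=-\ell$. The first inequality says $\sigma_x<0$. It holds at $t=0$, when all graphs have density one. On bounded time intervals it also holds for large $x$, as the density of $\bar M^\ell$ is at least $\exp(-C_\eps te^{-\alpha x})$. As long as it holds, $M$ stays below the graph with the same front, and so remains in the foliated region.

Suppose $\sigma_x$ vanishes for the first time at $(x,t)$. Let $Z$ be the graph through that point, and $\Delta=M-Z$. From $D_tM=0$ we get $D_t\sigma=A\,(h[M]-h[\bar M^\ell])$. Since $\Delta(x)=\Delta_x(x)=0$,
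\[
0\leq D_t\sigma_x=A\int(k_x+pk)\Delta(y)dy.
\]
But $\Delta\geq0$ for $y<x$, $\Delta\leq0$ for $y>x$, and $\Delta\not\equiv0$. By \eqref{eq:sign} and \eqref{eq:cone}, the integral is negative, a contradiction.
\end{proof}

\subsection{Barriers}
It is convenient to freeze the foliation at time $\bar T$. We call the functions
\[
Z=\bar M^\ell(\cdot,\bar T),\qquad\ell\geq0,
\]
the \emph{leaves}. Their graphs foliate $\cD=\{(x,m):0\leq m\leq M_*(x)\}$, smoothly up to the boundary. Let $Z_a$ be the leaf with front $a$. From now on $W,A,B,p,b,\theta$ refer to the leaves.

Each leaf satisfies \eqref{eq:cone}, with $h=h[Z]$ and $t=\bar T$. If its support meets $\{x\leq x_2\}$, then $e^{-\alpha\ell}\bar T\geq t_0$, so $\ell\leq C$. Hence \eqref{eq:E2}, \eqref{eq:E3}, Lemma \ref{lem:comm} and \eqref{eq:strict} hold on such leaves for $x\leq x_2$. Let $S(x,m)$ be the slope of the leaf through $(x,m)$. Then
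\begin{equation}\label{eq:S}
m\,\pa_m\log(S/m)=\theta W_x/W-1=-b\leq0.
\end{equation}

Given $\phi(x,t)$, write $\tilde M=e^{-\phi}M$, and consider its graph over $[a,\infty)$. We say that $\phi$ is
\begin{itemize}
\item an \emph{upper barrier} if the graph lies in $\cD$, and $\tilde M_x<S(x,\tilde M)$;
\item a \emph{lower barrier} if $\tilde M_x>S(x,\tilde M)$ at every point of the graph in $\cD$.
\end{itemize}
In both cases the graph crosses each leaf at most once. In particular, an upper barrier $\phi_+$ and a lower barrier $\phi_-$ give
\begin{equation}\label{eq:sandwich}
e^{\phi_-}Z_a\leq M\leq e^{\phi_+}Z_a.
\end{equation}
Below, the upper sign always refers to upper barriers.

Let $-\sigma$ be the parameter of the leaf through $(x,\tilde M)$. Then $\tilde M_x-S=W\sigma_x$, and
\begin{equation}\label{eq:sigma}
D_t\sigma=(A+\phi_xB)h[M]-\phi_tB.
\end{equation}
A \emph{contact} is a point where $\sigma_x=0$, at a time when the barrier inequality holds in its non-strict form. At a contact, $D_t\sigma_x=A\Gamma$, where
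\begin{equation}\label{eq:Gamma}
\begin{split}
\Gamma={}&(1+\theta\phi_x)(\pa_x+p)h[M]+\big((b-p\theta)\phi_x+\theta\phi_{xx}\big)h[M]\\
&-b\phi_t-\theta\phi_{xt}.
\end{split}
\end{equation}
Let $Z$ be the leaf at the contact, and $\Delta=M-e^\phi Z$. As in Proposition \ref{prop:extremal},
\begin{equation}\label{eq:gain}
(\pa_x+p)h[\Delta]=\mp\cG,\qquad\cG=\int|k_x+pk|\,|\Delta|\,dy.
\end{equation}

\begin{lemma}\label{lem:barrier}
Suppose $\phi$ is a barrier at some time. It remains a barrier up to time $T$ provided that
\begin{enumerate}
\item on compact time intervals, the barrier condition holds for all large $x$;
\item $\pm\Gamma<0$ at every contact;
\item in the lower case, $(1+\theta\phi_x)h[M]>\theta\phi_t$ wherever $\tilde M=M_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the upper case, $\tilde M\leq Z_a<M_*$, so the graph cannot leave $\cD$ before a contact occurs. In the lower case, (3) and \eqref{eq:sigma} show that characteristics can leave $\cD$, but cannot enter it. So in both cases, by (1), a first failure is a contact whose backward characteristic lies in $\cD$. This forces $\pm D_t\sigma_x\geq0$, which contradicts (2).
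\end{proof}

\subsection{Rough barriers}
In the rest of this section and in the next, we assume
\begin{equation}\label{eq:norm}
\rho_0\text{ is nondecreasing},\quad\mu_0\leq\rho_0\leq\tfrac12\ \text{ on }[a_0,\infty),\quad2\bar T\leq T\leq4\bar T.
\end{equation}
Constants may now depend on $\mu_0>0$.

\begin{proposition}\label{prop:rough}
There is a constant $q_0>0$ such that, on $[\bar T,T)$, $\phi=0$ is an upper barrier and $\phi=-q_0$ is a lower barrier. If also $a\leq x_2$, then
\begin{equation}\label{eq:rough}
M\asymp M_*\ \text{ on }[a+1,\infty),\qquad|\dot a|\asymp H_*(a),\qquad T-t\leq C/H_*(a).
\end{equation}
\end{proposition}
\begin{proof}
At time $\bar T$, $\phi=0$ is an upper barrier by Proposition \ref{prop:extremal}. Condition (1) holds as in that proof. At a contact, $\Gamma=-\cG+(\pa_x+p)h[Z]<0$ by \eqref{eq:cone}.

Next, take $\phi=\log(\mu_0/2)-t/\bar T$. It is a lower barrier at $t=0$, since leaves have density at most one. For large $x$, the graph lies above $\cD$, as $M\geq M_0$. Condition (3) follows from \eqref{eq:inward}. At a contact, $\Gamma\geq\cG+(1-e^\phi)b/\bar T>0$. So $\phi$ is a lower barrier on $[0,T)$. By \eqref{eq:S}, so is $-q_0=\log(\mu_0/2)-4$.

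Finally, \eqref{eq:rough} follows from \eqref{eq:sandwich}, \eqref{eq:front} and Proposition \ref{prop:unif}.
\end{proof}

\section{Improvement of the barriers}\label{sec:contr}
We now close the gap between the two barriers near the focusing point.

\begin{theorem}\label{thm:contr}
Assume \eqref{eq:norm}. There are constants $a_1<0$ and $0<\kappa<\nu\leq\nu_0/2$, and a number $q$ with $|q|\leq C$, such that
\begin{equation}\label{eq:contr}
\Big|\log\frac{M(a+\xi,t)}{Z_a(a+\xi)}-q\Big|\leq Ce^{\kappa a+\nu\xi}\qquad\text{whenever }a=a(t)\leq a_1,\ \xi>0.
\end{equation}
\end{theorem}

The idea is as follows. The solution cannot be close to two different multiples of the foliation. So one of the two barriers has a large term $\cG$, which allows us to move it inward. Outer scales evolve too slowly to follow, and we let the barriers widen there.

\subsection{Construction}
We choose constants in the following order: $\nu$ and $\eta$ small, $D$ and $L$ large, $\kappa\leq\nu/2$ small, and $a_1$ sufficiently negative. By \eqref{eq:rough} and $T-\bar T\geq t_0$, the front reaches $a_1$ after time $\bar T$. From then on, we use the variables
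\[
s=a_1-a(t),\qquad\xi=x-a(t),\qquad\delta(s)=\kappa(q_0+2)e^{-\kappa s}.
\]
Fix a smooth nonincreasing function $\omega_1$, equal to $1$ for $\xi\leq2$ and to $0$ for $\xi\geq3$. Put $\omega=\omega_1+(1-\omega_1)\eta e^{\nu\xi}$, and
\[
\phi_\pm=\pm\psi_\pm,\qquad\psi_\pm=q_\pm(s)+\log\big(1+\delta(s)\omega(\xi)\big).
\]
We measure the distance from $M$ to the deformed leaves by
\[
d_\pm=\inf_Z\int_{a+1}^{a+3}\min\big\{1,|\log M-\phi_\pm-\log Z|\big\}dy.
\]
It is Lipschitz in $q_\pm$ and continuous in $s$. We define $q_\pm$ by
\begin{equation}\label{eq:ode}
\frac{dq_\pm}{ds}=D\delta-i_\pm,\qquad i_\pm=\min\{(2D+2)\delta,\ c_1d_\pm\},
\end{equation}
with $q_+(0)=1$ and $q_-(0)=q_0+1$. Here $c_1=c_1(L)>0$ is chosen so that
\begin{equation}\label{eq:gain2}
\cG\geq4c_1|\dot a|d_\pm\geq4|\dot a|\,i_\pm\qquad\text{at every contact with }\xi\leq L.
\end{equation}
This is possible by \eqref{eq:rough}, since $|k_x+pk|\geq c(L)e^{-\beta a}$ for $y\in[a+1,a+3]$.

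\begin{lemma}\label{lem:osc}
If $\kappa$ is small, then $\Omega:=q_++q_-\leq\delta/\kappa$ for all $s\geq0$.
\end{lemma}
\begin{proof}
Take two leaves $Z^\pm$ which are positive at $y\in[a+1,a+2]$, and let $g=\log(Z^-/Z^+)$. Up to sign, $g$ is the integral of $1/B$ over the parameters of the leaves between them. By \eqref{eq:strict}, $g(y+1)$ lies between $0$ and $e^{-c}g(y)$. Hence, for $\Omega\geq0$,
\[
|\Omega-g(y)|+|\Omega-g(y+1)|\geq(1-e^{-c})\Omega.
\]
On $[a+1,a+3]$, we have $\phi_++\log Z^+-\phi_--\log Z^-=\Omega-g+O(\delta)$. If instead one of the leaves vanishes at $y$, the corresponding integrand in $d_\pm$ equals one. Therefore
\[
d_++d_-\geq c\,\Omega-C\delta\qquad\text{if }0\leq\Omega\leq q_0+2.
\]
Suppose $\Omega=\delta/\kappa$, as is the case at $s=0$. For small $\kappa$, one of $i_\pm$ then equals $(2D+2)\delta$. So $\Omega'\leq-2\delta<(\delta/\kappa)'$, and the lemma follows.
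\end{proof}

\subsection{Proof of Theorem \ref{thm:contr}}
We show that $\phi_\pm$ are barriers, applying Lemma \ref{lem:barrier} to both at once. We omit the subscripts on $\phi,\psi$ and $i$.

On a leaf with $Z(x)\geq cM_*(x)$ and $x\leq x_2$, we have $\theta\geq c$, since $Z_x\leq CM_*$. So \eqref{eq:strict} gives
\begin{equation}\label{eq:b0}
b\geq c\qquad\text{at such points.}
\end{equation}
At $s=0$, we have $\psi_x\geq0$ outside $2\leq\xi\leq3$. There the barrier inequalities follow from Proposition \ref{prop:rough} and \eqref{eq:S}. For $2\leq\xi\leq3$, the extra unit in $q_\pm(0)$ changes $S/m$ by a definite amount, by \eqref{eq:S} and \eqref{eq:b0}. This exceeds $|\psi_x|\leq C\kappa$. So $\phi_\pm$ are barriers initially.

Up to the first contact, \eqref{eq:sandwich} holds both for $\phi_\pm$ and for the rough barriers. Comparing them at $\xi=1$ gives $q_+\geq-q_0-1$, $q_-\geq-1$ and $\Omega\geq-2\delta$. With Lemma \ref{lem:osc},
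\begin{equation}\label{eq:qbound}
|q_\pm|\leq2q_0+3,\qquad-2\delta\leq\Omega\leq\delta/\kappa.
\end{equation}
Where $\xi\geq3$ and $\psi\geq q_0$, the barrier conditions again follow from Proposition \ref{prop:rough}. This gives condition (1). It also shows that $|\phi|\leq C$ and $\delta\omega\leq C$ at any contact. For $\xi\geq3$ we have $\delta\omega\geq\delta(0)\eta e^{\nu(x-a_1)}$. So every contact has $x\leq x_2$, if $a_1$ is sufficiently negative.

At fixed $x$, the $s$-derivative of $\log(1+\delta\omega)$ is $O(\delta)$ in $C^1$ for $\xi\leq3$. For $\xi\geq3$ it equals $(\nu-\kappa)\delta\omega/(1+\delta\omega)$, which increases in $x$. We take $L$ with $\nu\omega(L)\geq4(2D+2)$, and $\kappa$ so small that $\delta\omega(L)\leq1$. For large $D$, we obtain
\begin{equation}\label{eq:psit}
\psi_t\geq|\dot a|\big(\tfrac34D\delta-i\,\one_{\{\xi\leq L\}}\big),\qquad\psi_{xt}\geq-C\delta|\dot a|.
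\end{equation}
Also,
\begin{equation}\label{eq:psix}
|\phi_x|+|\phi_{xx}|\leq C\min\{\nu,\ \delta e^{\nu\xi}\},
\end{equation}
so $|\theta\phi_x|\leq\frac12$ for small $\nu$.

We check condition (3). For $\xi>L$ it is clear, since $\phi_t=-\psi_t<0$. If $\xi\leq L$ and $\tilde M=M_*$, then $M\geq cM_*$, and \eqref{eq:inward} gives $h[M]\geq c(L)|\dot a|$. On the other hand, $\phi_t\leq(2D+2)\delta|\dot a|$. So (3) holds for small $\kappa$.

It remains to check condition (2). By \eqref{eq:cone}, at a contact we have
\[|e^\phi(\pa_x+p)h[Z]|\leq C_1b.\]
Since $\delta|\dot a|\geq c\kappa e^{-\nu_0a_1}$, we may assume $2C_1\leq\frac14D\delta|\dot a|$. Then \eqref{eq:gain2}, \eqref{eq:psit} and $b\leq1$ give
\begin{equation}\label{eq:good}
b\,(2C_1-\psi_t)\leq\tfrac14\cG-\tfrac12bD\delta|\dot a|.
\end{equation}
There are two cases.

\subsection*{Case 1: $0\leq\xi\leq1$}
Here we have no lower bound on $b$, but $\phi$ is constant in $x$ for $\xi\leq2$. By \eqref{eq:Gamma} and \eqref{eq:gain},
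\[
\pm\Gamma\leq-\cG+b\,(2C_1-\psi_t)\pm\int_{a+2}^\infty(k_x+pk)\big(e^{\phi(y)}-e^{\phi(x)}\big)Z(y)dy.
\]
By the shape of $\omega$,
\[
\pm\big(e^{\phi(y)}-e^{\phi(x)}\big)\leq-c\delta\,\one_{[a+3,a+4]}(y)+C\eta\delta e^{\nu(y-a)}.
\]
Moreover $Z\leq M_*$, and $Z\geq cM_*$ on $[a+3,a+4]$ by \eqref{eq:E2}. So the integral term is at most $(C\eta-c)\delta H_*(a)$, which is negative for small $\eta$. With \eqref{eq:good}, we get $\pm\Gamma<0$.

\subsection*{Case 2: $\xi\geq1$}
Now $Z(x)=e^{-\phi}M\geq cM_*(x)$, so $b\geq c$ by \eqref{eq:b0}. Write
\[
h[M]=e^\phi h[Z]+\cC+h[\Delta].
\]
Lemma \ref{lem:comm} with $g=e^\phi$, together with \eqref{eq:E1}, gives
\[
|\cC|+|\cC_x|\leq C\delta e^{\nu\xi}H_*(x)\leq C\delta|\dot a|.
\]
By \eqref{eq:sign}, $k\leq C|k_x+pk|$ for $y\leq x+1$. For larger $y$, we have $|\Delta|\leq Ce^{\nu(y-x)}M_*(y)$. Hence $|h[M]|\leq C\cG+CH_*(x)$. We insert these bounds in \eqref{eq:Gamma}, and use \eqref{eq:gain}, \eqref{eq:psit} and \eqref{eq:psix}:
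\[
\pm\Gamma\leq-\big(\tfrac12-C\nu\big)\cG+b\,(2C_1-\psi_t)+C\delta|\dot a|\leq(C-cD)\delta|\dot a|.
\]
The last step uses \eqref{eq:good} and the smallness of $\nu$. The constants here do not depend on $D$, $L$, $\kappa$ or $a_1$. So $\pm\Gamma<0$ for large $D$.

\medskip
We conclude that $\phi_\pm$ are barriers for all $s\geq0$. By \eqref{eq:ode}, $|q_\pm'|\leq C\delta$. By \eqref{eq:qbound}, $q_+$ and $-q_-$ converge to a common limit $q$, with error $O(e^{\kappa a})$. Now \eqref{eq:sandwich} gives \eqref{eq:contr}. \qed

\section{Proof of the main theorems}\label{sec:proof}

\subsection{The profile for the regularized equation}
Let $\Sigma_a(\xi)$ be the value of $\bar M$ at $a+\xi$, at the time when its front is at $a$. For $0\leq\lambda\leq\frac1\alpha\log2$, the density $\frac12\one_{\{x>\lambda\}}$ satisfies \eqref{eq:norm}. When its solution has front $a$, the value at $a+\xi$ is $\frac12e^{n\lambda}\Sigma_{a-\lambda}(\xi)$. Subtracting \eqref{eq:contr} for $\lambda$ from \eqref{eq:contr} for $0$, we get
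\[
|\log\Sigma_a(\xi)-\log\Sigma_{a-\lambda}(\xi)-g(\lambda)|\leq Ce^{\kappa a+\nu\xi},
\]
with a bounded function $g$. Letting $a\to-\infty$ shows that $g$ is additive, so $g(\lambda)=(n+\gamma_\eps)\lambda$ for some $\gamma_\eps$. The errors are summable, and hence $e^{-(n+\gamma_\eps)a}\Sigma_a$ converges to a convex function $\Phi_\eps$ at the same rate.

By Proposition \ref{prop:unif}, $\Phi_\eps(\xi)$ is bounded above and below for each $\xi>0$, uniformly in $\eps$. Likewise,
\begin{equation}\label{eq:power}
M_*(x)\asymp e^{(n+\gamma_\eps)x}\quad(x\leq0),\qquad0\leq\gamma_\eps\leq\alpha-\nu_0.
\end{equation}

Now let $\rho_0$ satisfy \eqref{eq:h1}-\eqref{eq:h2}. Approximate it by smooth nondecreasing densities on $[a_0,\infty)$ with the same bounds. Lemma \ref{lem:comp}(1) gives $T_\eps\geq c$, and comparison with a rescaling of $\bar M$ gives $T_\eps\leq C$. So bounded scalings \eqref{eq:scale} reduce us to \eqref{eq:norm}. Theorem \ref{thm:contr} then gives $K_\eps\asymp1$ such that, for $a\leq-C$,
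\begin{equation}\label{eq:profile}
\Big|\log\frac{M^\eps(a+\xi,t)}{K_\eps e^{(n+\gamma_\eps)a}\Phi_\eps(\xi)}\Big|\leq Ce^{\kappa a+\nu_0\xi/2}.
\end{equation}
Here $C$ and $\kappa>0$ depend on $\rho_0$, but not on $\eps$.

By \eqref{eq:rough} and \eqref{eq:E1},
\[
\int_0^\infty J(\xi)e^{\nu_0\xi/2}M^\eps(a+\xi,t)d\xi\leq Ce^{(n+\gamma_\eps)a}.
\]
Fatou's lemma gives the corresponding bound for $\Phi_\eps$. We can therefore insert \eqref{eq:profile} in \eqref{eq:front}, and find
\[
-\dot a=K_\eps v_\eps e^{-(\alpha-\gamma_\eps)a}\big(1+O(e^{\kappa a})\big),\qquad v_\eps=\int_0^\infty J\Phi_\eps\asymp1.
\]
Integration yields
\begin{equation}\label{eq:law}
(\alpha-\gamma_\eps)v_\eps K_\eps(T_\eps-t)=e^{(\alpha-\gamma_\eps)a}\big(1+O(e^{\kappa a})\big).
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
Fix a sequence $\eps\to0$ along which $\gamma_\eps\to\gamma$, $v_\eps\to v$, and $\Phi_\eps\to\Phi$ locally uniformly. These limits do not depend on $\rho_0$. We have $\liminf T_\eps\geq T$ by Proposition \ref{prop:exist}. If a subsequence of $T_\eps$ had a larger limit, then \eqref{eq:law} would produce a solution with a hole beyond time $T$. Hence $T_\eps\to T<\infty$. By Lemma \ref{lem:comp}(1), $M^\eps(\cdot,T_\eps)\to M(\cdot,T)$.

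Passing to a further subsequence, we get $K_\eps\to K>0$, and the fronts converge locally uniformly for $t<T$ near $T$. So \eqref{eq:power}, \eqref{eq:profile} and \eqref{eq:law} hold for $\eps=0$. Since $\Phi>0$ on $(0,\infty)$, the limit of the fronts is $\log R(t)$.

Define, for $t<0$,
\[
\mathcal M(x,t)=e^{(n+\gamma)a_*(t)}\Phi\big(x-a_*(t)\big),\qquad e^{(\alpha-\gamma)a_*(t)}=(\alpha-\gamma)v|t|.
\]
By \eqref{eq:profile} and \eqref{eq:law}, as $\lambda\to0$,
\begin{equation}\label{eq:blowup}
\lambda^{-n-\gamma}M(x+\log\lambda,T+\lambda^{\alpha-\gamma}t)\to K\mathcal M(x,Kt),
\end{equation}
locally uniformly for $t<0$. The left side is at most $Ce^{(n+\gamma)x}$, and $\gamma<\alpha$. So $\mathcal M$ is a solution by stability.

We extend \eqref{eq:blowup} to $t=0$. Let $\chi\geq0$ be a fixed bump centered at $x$. By \eqref{eq:inward} and \eqref{eq:Theta},
\[
0\leq\frac d{dt}\int\chi M^\eps\leq CM_*(x)\int\chi\,h[M^\eps]\leq CM_*(x)H_*(x).
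\]
Thus the functions in \eqref{eq:blowup} are locally uniformly Lipschitz in $x$, and their local averages are uniformly Lipschitz in $t\leq0$. They are equicontinuous, and \eqref{eq:blowup} holds locally uniformly up to $t=0$. By self-similarity, $\mathcal M(x,0)$ is a multiple of $e^{(n+\gamma)x}$. The multiple is positive, as $\mathcal M$ is nondecreasing in $t$. Using the first scaling in \eqref{eq:scale} and changing $K$ accordingly, we normalize it to be $1/(n+\gamma)$.

Let $\varrho$ be the density of $\mathcal M$. All densities here are monotone, so convergence of the mass functions implies convergence of the densities, in $L^1_{loc}$ and at continuity points of the limit. This gives \eqref{eq:conv} and the limit of $\rho(r,T)/r^\gamma$. The limit for $R(t)$ is \eqref{eq:law}.

Finally, we show $\gamma>0$. By \eqref{eq:E3}, $\int\chi\,h[M_*]\geq cH_*(x)$ for all sufficiently negative $x$. By \eqref{eq:Theta} and dominated convergence, this bound survives both $\eps\to0$ and the limit \eqref{eq:blowup} for $\bar M$. Hence $h[e^{(n+\gamma)x}]\neq0$. Since $h[e^{nx}]=0$, we have $\gamma\neq0$. \qed

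\subsection{Proof of Theorem \ref{thm:sharp}}
By scaling, assume $\mu=1$. Approximate $\rho_0$ by smooth densities with $\sup\rho_0^\eps<1$. If $t<T$, then $t<T_\eps$ for small $\eps$, and \eqref{eq:extremal} reads
\[
\rho^\eps(r,t)\leq\bar\rho^\eps\big((\bar T_\eps/t)^{1/\alpha}r,\ \bar T_\eps\big).
\]
The mass functions of both sides converge as $\eps\to0$. This gives the first inequality in \eqref{eq:sharp}, and it extends to $t=T$ by the continuity of $M$. The equality case follows from \eqref{eq:scale}. The second inequality follows from $\bar\rho\leq1$ and Theorem \ref{thm:main}. \qed

\section{Further discussions}\label{sec:discuss}
Our theorems concern viscosity solutions of \eqref{eq:M}. For $\alpha\leq1$, a bounded H\"older continuous radial density has a continuous velocity. So the radial weak solutions covered by \cite{CSV,CV2} solve \eqref{eq:M} classically, and Theorem \ref{thm:sharp} applies to them. For $\alpha>1$, we have not shown that every radial weak solution is a viscosity solution.

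Assumption \eqref{eq:h2} is used only for the lower barriers. We expect Theorem \ref{thm:main} to hold for all nontrivial radial data with a hole, but in that generality we prove only the upper bound \eqref{eq:sharp}.

Without radial symmetry, the optimal H\"older exponent remains open. Theorem \ref{thm:main} shows that it cannot exceed $\gamma(n,\alpha)$. The local equation has nonradial self-similar focusing solutions for suitable nonlinearities \cite{AA2}, so other profiles may occur here as well. Our proof also gives no formula for $\gamma$, and it would be interesting to find its behavior as $\alpha\to0$ and $\alpha\to2$.

\end{document}
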